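\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3cm,right=3cm]{geometry}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\theoremstyle{definition}
\declaretheorem[name=Theorem]{theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Mon}{Mon}
\newcommand{\negl}{O(n^{-\infty})}
\newcommand{\inn}{\mathrm{in}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Holonomy of Read--Rezayi bundles\\ on the quasihole moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a spectral gap implies the Moore--Read conjecture, ``holonomy equals monodromy'', for the fermionic Read--Rezayi states in the plane at every filling $k/(k+2)$. For well separated quasiholes in a droplet of $n$ electrons, the Berry holonomy along a braid equals the Aharonov--Bohm phase times the monodromy of the conformal blocks, up to an error smaller than any power of $1/n$. To the same accuracy, the blocks are orthonormal and locally indistinguishable. The only hypothesis is the gap of the translation invariant parent Hamiltonian. Nothing is assumed about screening or pinning potentials. For the Laughlin state at filling $1/3$ the gap is known, and we obtain the Arovas--Schrieffer--Wilczek formula unconditionally. For the Pfaffian state at filling $1/2$, non-abelian Ising statistics follows from the gap announced by Seidel and Tang. At filling $3/5$, Fibonacci statistics is reduced to the gap conjecture, which remains open.
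\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Read--Rezayi wave-functions and quasihole moduli space}

Moore and Read \cite{MR} proposed that quantum Hall states can be written as conformal blocks, and that their quasiholes can obey non-abelian statistics. The main examples form the Read--Rezayi series \cite{RR}. Fix $k\geq1$ and set $b=k+2$, $\nu=k/b$. The state of $n$ electrons with $m$ quasiholes, where $k$ divides $2n+m$, is
\begin{equation}\label{eq:Psi}
\Psi_F(z|w)=F(z|w)\,U(z|w),\qquad
U=\prod_{\mu<\mu'}(z_\mu-z_{\mu'})^{\frac bk}\prod_{\mu,\gamma}(z_\mu-w_\gamma)^{\frac1k}\prod_{\gamma<\gamma'}(w_\gamma-w_{\gamma'})^{\frac1{kb}} .
\end{equation}
Here $F$ runs over the space $\mathcal B$ of conformal blocks $\langle\sigma(w_1)\cdots\sigma(w_m)\psi(z_1)\cdots\psi(z_n)\rangle$ of the $\mathbb Z_k$ parafermion theory. Scalar products are taken with the measure $\prod_\mu e^{-|z_\mu|^2}d^2z_\mu/\pi$, and the electrons fill a disc of radius $R=\sqrt{n/\nu}$. For $k=1$ the block is constant and \eqref{eq:Psi} is the Laughlin state at filling $1/3$. For $k=2$ it is the Pfaffian state at filling $1/2$, the standard model for the $5/2$ plateau.

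As $w$ varies, these states span a holomorphic vector bundle $V$ over the moduli space of $m$ distinct unordered points. Its Chern connection for the $L^2$ metric is the Berry connection. A braid $\beta$ thus acts on a fiber in two ways: by Berry holonomy $\Hol(\beta)$, and by analytic continuation $\Mon(\beta)$ of \eqref{eq:Psi}. The first action defines the statistics of the quasiholes, while the second is the one that can be computed. The Moore--Read conjecture states that for well separated quasiholes
\begin{equation}\label{eq:conj}
\Hol(\beta)\simeq e^{-\frac{2i}{b}\mathcal A(\beta)}\Mon(\beta),\qquad \mathcal A(\beta)=\frac1{2i}\sum_\gamma\int_\beta\bar w_\gamma\,dw_\gamma ,
\end{equation}
where $\mathcal A(\beta)$ is the enclosed area.

For Laughlin states, \eqref{eq:conj} is the prediction of Arovas, Schrieffer and Wilczek \cite{ASW}, whose derivation assumes screening in a Coulomb plasma. For the Pfaffian, the monodromy was found by Nayak and Wilczek \cite{NW}. Bonderson, Gurarie and Nayak \cite{BGN} derived \eqref{eq:conj} in that case assuming screening in a two-component plasma. Read \cite{Read} argued that it holds whenever a certain perturbation of the conformal field theory flows to a massive phase. Numerical evidence is given in \cite{WERB,Wang}, and a rigorous treatment of the filled Landau level in \cite{LLR}.

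On compact Riemann surfaces, Dupont and Klevtsov \cite{DK} computed the Chern character of the Laughlin quasihole bundle and matched its terms with the two factors of \eqref{eq:conj}. See also \cite{Eum} for the explicit monodromies. As they point out, Chern classes do not determine the holonomy. Here we compute the connection itself, in the plane.

\subsection{Parent Hamiltonians}

Let $\Delta$ be the Vandermonde determinant. Let $Z_n$ be the space of square integrable antisymmetric entire functions $\eta$ of $n$ variables such that $\eta/\Delta$ vanishes when $k+1$ variables coincide. It is the kernel of the parent Hamiltonian
$$H=\sum_{I\subset\{1,\dots,n\},\ |I|=k+1}P_I ,$$
where $P_I$ projects the particles of $I$ onto their lowest relative angular momentum. The elements of $Z_n$ are called zero modes. They include all quasihole and edge states. The gap conjecture for $H$ is the following statement.

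\medskip\noindent
$(\mathrm G_k)$\quad There is $\kappa>0$ such that, for all large $n$, the spectrum of $H$ does not meet $(0,\kappa)$.
\medskip

For $k=1$ the gap on large spheres was proved in \cite{OAI,SK}, uniformly in the number of particles. Letting the flux tend to infinity at fixed $n$ and fixed degree gives $(\mathrm G_1)$; see also \cite{Gao,ST}. Seidel and Tang \cite{ST} proved the bosonic analogue of $(\mathrm G_2)$ and announced $(\mathrm G_2)$ itself, with $\kappa=1/100$. They note that passing from such a gap to braiding requires information on the scalar products of quasihole states. We show that the gap supplies this information.

\subsection{Main results}

Fix $m$ and $\delta>0$, and let
$$\mathcal M_\delta=\{w:\ |w_\gamma|\leq(1-\delta)R,\ \ |w_\gamma-w_{\gamma'}|\geq\delta R\text{ for }\gamma\neq\gamma'\}.$$
We write $\partial_\gamma=\partial/\partial w_\gamma$, and $\negl$ for a quantity which is $O(n^{-p})$ for every $p$.

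\begin{restatable}[Holonomy equals monodromy]{theorem}{mainhol}\label{thm:hol}
Suppose $(\mathrm G_k)$. Uniformly in $w\in\mathcal M_\delta$ and $F,F'\in\mathcal B$,
$$\langle\Psi_{F'},\partial_\gamma\Psi_F\rangle=\frac{\bar w_\gamma}{b}\langle\Psi_{F'},\Psi_F\rangle+\negl\,\|\Psi_{F'}\|\,\|\Psi_F\|.$$
For every braid $\beta$ in $\mathcal M_\delta$ whose length is bounded by a fixed power of $n$, we have in operator norm
$$\Hol(\beta)=e^{-\frac{2i}{b}\mathcal A(\beta)}\Mon(\beta)+\negl .$$
\end{restatable}

The monodromy preserves a positive hermitian form $(\cdot,\cdot)$ on $\mathcal B$, unique up to scale. The next result identifies it with the $L^2$ metric. Local observables are defined in Definition \ref{def:local}.

\begin{restatable}[Orthonormality and local indistinguishability]{theorem}{maingram}\label{thm:gram}
Suppose $(\mathrm G_k)$. There are constants $\lambda_n>0$ such that, uniformly in $w\in\mathcal M_\delta$ and unit vectors $F,F'\in\mathcal B$,
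$$\langle\Psi_{F'},\Psi_F\rangle=\lambda_n\,e^{\frac1b\sum_\gamma|w_\gamma|^2}\big((F',F)+\negl\big).$$
Moreover, the compression to the fiber $V_w$ of a local observable, placed anywhere in the plane, is a scalar up to $\negl$.
\end{restatable}

\begin{corollary}
(i) At filling $1/3$, with no hypothesis, a counterclockwise exchange $\beta$ of two quasiholes has Berry phase $-\frac23\mathcal A(\beta)+\frac\pi3+\negl$.

(ii) At filling $1/2$, the bound announced in \cite{ST} implies that the Berry holonomy converges projectively to the Ising representation of \cite{NW}.

(iii) At filling $3/5$, $(\mathrm G_3)$ implies that it converges projectively to the Fibonacci representation. For $m\geq4$ its image is dense in the projective unitary group \cite{FLW}.
\end{corollary}

We do not prove any gap here. Part (ii) depends on an announcement whose proof we have not seen, and $(\mathrm G_k)$ is open for $k\geq3$. The theorems concern the Berry connection of $V$, and we do not construct a pinning potential realizing it dynamically.

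The main difficulty is that the gap does not isolate $V_w$. It only isolates the infinite-dimensional space $Z_n$, inside which quasiholes and the edge move at no cost. We get around this by removing $k$ electrons at a point $u$. After division by its forced zeroes, the resulting amplitude is entire in $u$, and a Liouville argument shows that the state is translation invariant away from the quasiholes. The conformal Ward identity then gives the connection.

Section \ref{sec:states} collects the exact identities. Section \ref{sec:estimates} contains the estimates which do not use the gap. Translation invariance is proved in Section \ref{sec:translation}, and the two theorems in Section \ref{sec:berry}.

\section{Read--Rezayi wave-functions with localized quasiholes}\label{sec:states}

\subsection{Geometric setting}

Let $\mathcal F$ be the one-particle Bargmann space. For each $y\in\mathbb C$ it has the orthonormal basis $e_p^y(z)=e^{\bar yz-|y|^2/2}(z-y)^p/\sqrt{p!}$. Let $c_p^y$ be the corresponding annihilation operators on the Fock space $\Lambda\mathcal F$, and let $c^\#$ stand for $c$ or $c^*$. With $\rho_y=c_0^{y*}c_0^y$ we have
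\begin{equation}\label{eq:second}
\Big\langle\xi',\sum_\mu f(z_\mu)\xi\Big\rangle=\frac1\pi\int f(y)\langle\xi',\rho_y\xi\rangle\,d^2y,\qquad
H=\frac{k+1}\pi\int\prod_{p=0}^kc_p^{y*}c_p^y\,d^2y .
\end{equation}
Let $P$ be the projector onto $\ker H$. Both $H$ and $P$ preserve the total degree. They commute with the generators $J=\sum_\mu z_\mu$ and $J^*=\sum_\mu\partial_{z_\mu}$ of the magnetic translations.

Let $\mathcal N_D$ be the number of particles in a disc $D$ of area $|D|$. The Toeplitz operator $\mathsf T$ with symbol $1_D$ has trace $|D|/\pi$, so every unit vector $\xi\in\Lambda\mathcal F$ satisfies
\begin{equation}\label{eq:pauli}
\langle\xi,e^{\mathcal N_D}\xi\rangle\leq\det(1+(e-1)\mathsf T)\leq e^{|D|}.
\end{equation}

\begin{definition}\label{def:local}
A \emph{local observable} at $x$ is a number preserving monomial of bounded degree in the $c_p^{y\#}$, with $p$ bounded and $|y-x|\leq n^{1/20}$. Its \emph{support} is the finite set of points $y$ which occur. We write $\hat B=PBP$.
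\end{definition}

\paragraph{Notations}
$D(x,r)$ is the disc of center $x$ and radius $r$. A point is in the \emph{bulk} if it lies in $D(0,(1-\delta)R)$, and a length is \emph{macroscopic} if it is at least $\delta R$. In both cases $\delta$ may be replaced by a smaller fixed number. Constants $C$ do not depend on $n$, $w$ or $F$. We write $\Psi=\Psi_F$, with $F$ scaled so that $\|\Psi\|=1$ at the point $w$ under consideration. The sign $\approx$ means equality up to $\negl$ in norm.

A zero mode with $n-O(1)$ particles is \emph{low-lying} if it is a polynomial of degree at most $n^2/2\nu+O(n)$. For $y$ in the bulk and $p$ bounded, the component of $e_p^y$ of degree $N\geq Cn$ is $O(e^{-N})$. Hence a bounded number of operators $J$, $J^*$ and $\hat B$, with $B$ in the bulk, turn a low-lying state into a low-lying state plus an exponentially small tail. We drop such tails without comment.

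We use the following standard properties of the parafermion blocks \cite{ZF,RR,TK,Wenzl,SB}.

\begin{itemize}
\item[(C1)] $\Psi_F(\cdot|w)$ is a low-lying element of $Z_n$, holomorphic in $w$.
\item[(C2)] For $y_1+\dots+y_k=0$, $p_2=\sum y_i^2$ and $k\geq2$,
$$\Delta(y)^{2/k}F(u+y_1,\dots,u+y_k,z|w)=F^\flat(z|w)+\frac{b}{k-1}\,p_2\,\mathcal T(u)F^\flat(z|w)+O(|y|^3).$$
Here $F^\flat$ is a block with $n-k$ fields $\psi$, and the stress tensor acts by
$$\mathcal T(u)=\sum_\mu\Big(\frac{h_\psi}{(u-z_\mu)^2}+\frac{1}{u-z_\mu}\partial_{z_\mu}\Big)+\sum_\gamma\Big(\frac{h_\sigma}{(u-w_\gamma)^2}+\frac{1}{u-w_\gamma}\partial_\gamma\Big),$$
with $h_\psi=\frac{k-1}k$ and $h_\sigma=\frac{k-1}{2kb}$. The coefficient $\frac b{k-1}$ is twice the inverse central charge. For $k=1$, $F^\flat$ is constant and $\mathcal TF^\flat=0$.
\item[(C3)] Up to a unitary character, $\Mon$ is the Jones representation on the $SU(2)_k$ fusion space of $m$ spins $\frac12$ with total spin $0$ or $\frac k2$. It is unitary and irreducible. It remains irreducible under braids of $m-1$ strands, since these have only one possible total spin.
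\end{itemize}

\subsection{Removing a cluster of particles}

For antisymmetric $\eta$ and $\sum y_i=0$, expand
$$\frac{\eta(u+y_1,\dots,u+y_k,z)}{\Delta(y)}=\mathrm{const}\cdot\big(A(u)\eta+p_2\,A_2(u)\eta+O(|y|^3)\big).$$
The constant is fixed by $A(0)=c^0_0\cdots c^0_{k-1}$, and $A_2=0$ if $k=1$. The operators
\begin{equation}\label{eq:cov}
a_u=e^{-k|u|^2/2}A(u)=c_0^u\cdots c_{k-1}^u,\qquad e^{-k|u|^2/2}(\partial_u-k\bar u)^jA(u),\qquad e^{-k|u|^2/2}A_2(u)
\end{equation}
are the magnetic translates of their values at $u=0$, which are polynomials in finitely many $c^0_p$. Set
$$Q(u)=\prod_{\mu=1}^{n-k}(u-z_\mu),\qquad W(u)=\prod_{\gamma=1}^m(u-w_\gamma),\qquad L(u)=\frac{k-1}bA_2(u)+\frac1{2kb}\partial_u^2A(u).$$

\begin{lemma}\label{lem:entire}
For $\eta\in Z_n$, the function $Q(u)^{-b}A(u)\eta$ is entire.
\end{lemma}

\begin{proof}
Write $\eta=\Delta f$. Then $A(u)\eta$ is proportional to $Q(u)^k\Delta(z)f(u,\dots,u,z)$. Where $k+1$ variables coincide, the derivatives of $f$ in these variables are equal by symmetry and sum to zero. So they vanish, and $Q(u)^2$ divides $f(u,\dots,u,z)$.
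\end{proof}

The stress tensor can be read off a wave-function by clustering its particles, see e.g.\ \cite{BGS}. We need this in the following form.

\begin{proposition}\label{prop:ward}
There is a polynomial $\Phi$, independent of $u$, such that $A(u)\Psi=Q(u)^bW(u)\Phi$. Furthermore,
\begin{align}
\partial_uA(u)\Psi&=\Big(\sum_\mu\frac b{u-z_\mu}+\sum_\gamma\frac1{u-w_\gamma}\Big)A(u)\Psi,\label{eq:wardJ}\\
L(u)\Psi&=\sum_\mu\Big(\partial_{z_\mu}\frac{A(u)\Psi}{u-z_\mu}+\frac{b\,A(u)\Psi}{(u-z_\mu)^2}\Big)+\sum_\gamma A(u)\Big(\frac{\partial_\gamma\Psi}{u-w_\gamma}+\frac{\Psi}{(u-w_\gamma)^2}\Big).\label{eq:wardT}
\end{align}
\end{proposition}

\begin{proof}
Let $X=\partial_u\log(Q^bW)$ and let $U^\flat$ be the factor $U$ for $n-k$ particles. Then
$$U(u+y,z|w)=\Delta(y)^{b/k}\,Q^bW\,U^\flat\Big(1+\frac{X'}{2k}p_2+O(|y|^3)\Big).$$
Absorb the normalizing constant in $F^\flat$ and set $\Phi=U^\flat F^\flat$. By (C2) we get $A\Psi=Q^bW\Phi$, hence \eqref{eq:wardJ}, and
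$$L\Psi=Q^bW\Big(U^\flat\mathcal TF^\flat+\frac{X^2}{2kb}\Phi+\frac{X'}{2b}\Phi\Big).$$
Moving $U^\flat$ through $\mathcal T$ replaces $h_\psi$ by $h_\psi+\frac b{2k}=\frac32$, replaces $h_\sigma$ by $h_\sigma+\frac1{2kb}=\frac1{2b}$, and subtracts $X^2/2kb$. The term $X'/2b$ lowers these two weights by $\frac12$ and $\frac1{2b}$. Therefore
$$L\Psi=Q^bW\Big(\sum_\mu\partial_{z_\mu}\frac{\Phi}{u-z_\mu}+\sum_\gamma\frac{\partial_\gamma\Phi}{u-w_\gamma}\Big).$$
Moving $Q^bW$ through the derivatives gives \eqref{eq:wardT}.
\end{proof}

\section{Estimates on zero modes}\label{sec:estimates}

\subsection{Incompressibility and the density of clusters}

The first lemma is an elementary orbital counterpart of the incompressibility estimates of \cite{LRY}.

\begin{lemma}\label{lem:incomp}
Let $y\in\mathbb C$. If $e^y_{p_1}\wedge e^y_{p_2}\wedge\cdots$ occurs in the expansion of a zero mode, then for all $\ell\geq0$,
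$$\sum_\mu(\ell-p_\mu)_+\leq\frac\nu2(\ell+2)^2.$$
\end{lemma}

\begin{proof}
Let $f\neq0$ be a symmetric polynomial in $j$ variables which vanishes when $k+1$ of them coincide. We first show $\deg f\geq j^2/k-j$, which is trivial for $j\leq k$. Let $s\leq k$ be the largest number of variables that can be set equal to $u$ without making $f$ zero. As in Lemma \ref{lem:entire}, the restriction is divisible by $\prod(u-z_\mu)^2$. Its leading coefficient in $u$ is a polynomial of the same kind in $j-s$ variables. By induction,
$$\deg f\geq2(j-s)+\frac{(j-s)^2}k-(j-s)=\frac{j^2}k-j+(2j-s)\Big(1-\frac sk\Big).$$
Thus a non-zero homogeneous element of $Z_j$ has degree at least $j^2/2\nu-3j/2$.

By translation we may take $y=0$. Suppose $j$ of the $p_\mu$ are less than $\ell$. Annihilating the other orbitals and taking a homogeneous component gives a non-zero element of $Z_j$ whose degree is the sum of these $j$ numbers. The left hand side is therefore at most $j(\ell+\frac32)-j^2/2\nu\leq\frac\nu2(\ell+\frac32)^2$.
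\end{proof}

\begin{lemma}\label{lem:cluster}
Fix $p$, and let $D_1,\dots,D_p$ be discs of macroscopic radius in the bulk. For $n$ large and $\xi$ low-lying,
$$\|\xi\|\leq C\sup_{u_i\in D_i}\|a_{u_1}\cdots a_{u_p}\xi\|.$$
\end{lemma}

\begin{proof}
Since $a_u$ preserves low-lying states, we may take $p=1$ and $\|\xi\|=1$. For a large fixed integer $\ell$ let
$$X_y=\frac2{\ell(\ell+1)}\sum_{j<\ell}(\ell-j)c_j^{y*}c_j^y .$$
By Lemma \ref{lem:incomp}, $\langle X_y\rangle\leq\nu+C/\ell$, where $\langle\cdot\rangle$ is the expectation in $\xi$. The operator $\frac1\pi\int X_y$ is the particle number, and $\frac1\pi\int|y|^2X_y$ is the degree up to $O(\ell n)$. It follows that
$$\int(R^2-|y|^2)_+\big(\nu+C/\ell-\langle X_y\rangle\big)\,d^2y\leq C(n^2/\ell+\ell n).$$
The integrand is non-negative. So the average of $\langle X_y\rangle$ over a macroscopic disc in the bulk is at least $\nu-C/\ell-o(1)$, with $C$ independent of $\ell$.

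Now write $A(u)=\sum_jA^{(j)}u^j$. The operators $X_0$ and $A^{(j)}$, $j\leq\ell^2$, involve finitely many orbitals. A Slater determinant made of orbitals below $\ell$ has degree at most $\ell^2$. A homogeneous state of such degree killed by these $A^{(j)}$ is killed by every $A(u)$, so it is a zero mode at level $k-1$. The proof of Lemma \ref{lem:incomp} thus gives $X_0\leq\nu'+C/\ell$ on the common kernel of these $A^{(j)}$, where $\nu'=\frac{k-1}{k+1}<\nu$. For $k=1$, $X_0$ vanishes on this kernel. By finite dimensionality there is $K_\ell$ with
$$X_0\leq\nu'+(C+1)/\ell+K_\ell\sum_{j\leq\ell^2}A^{(j)*}A^{(j)} .$$
Cauchy's estimates and translation give
$$\langle X_y\rangle\leq\nu'+(C+1)/\ell+K'_\ell\sup_{|u-y|\leq1}\|a_u\xi\|^2 .$$
Average over the disc concentric with $D_1$ of half its radius, and choose $\ell$ large compared to $1/(\nu-\nu')$.
\end{proof}

\begin{lemma}\label{lem:deriv}
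$\|\partial_\gamma\Psi\|\leq n^C\|\Psi\|$.
\end{lemma}

\begin{proof}
Division by $z-u$ sends $e^u_p$ to $e^u_{p-1}/\sqrt p$, and $\partial_{z_\mu}$ has norm $O(n)$ on polynomials of degree $O(n^2)$. By \eqref{eq:cov} and \eqref{eq:wardT}, the vector $a_u\sum_\gamma\partial_\gamma\Psi/(u-w_\gamma)$ therefore has norm at most $n^C\|\Psi\|$ for $u$ in the bulk, macroscopically far from the quasiholes. Let $u_1,\dots,u_m$ range over macroscopically separated discs of such points. The $a_{u_i}$ have norm one and commute up to sign. Inverting the Cauchy matrix $1/(u_i-w_\gamma)$ bounds each $a_{u_1}\cdots a_{u_m}\partial_\gamma\Psi$. We conclude by Lemma \ref{lem:cluster}.
\end{proof}

In particular $\|\Psi_F\|$ changes by a bounded factor when $w$ moves by $n^{-C}$. It cannot vanish at a point unless $F=0$, so $F\mapsto\Psi_F(\cdot|w)$ identifies $\mathcal B$ with $V_w$.

\subsection{A lower bound on the Coulomb potential}

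For a configuration of $n-k$ particles define
$$\phi(u)=2b\log|Q(u)|-k|u|^2,\qquad\text{so that}\qquad |a_u\Psi|^2=e^{\phi(u)}|W(u)|^2|\Phi|^2 .$$

\begin{proposition}\label{prop:potential}
Let $v$ be in the bulk. Outside a set of configurations of mass $\negl$ for the density $|a_v\Psi|^2$, we have
$$\phi(u)\geq\phi(v)-C\log^5n$$
for all $u$ in the bulk at distance at least $1/n$ from every particle.
\end{proposition}

\begin{proof}
Write $\mathbb E$ for integration against $|a_v\Psi|^2$, whose total mass is at most one. Let $\varsigma_r$ be the uniform probability measure on $D(0,r)$ and let $f=\phi*\varsigma_1$. This function is $Cn$-Lipschitz on $D(0,2R)$. Let $h$ be the harmonic function on $D(0,R)$ with boundary values $f$, and let $g=f-h$.

\emph{Step 1.} We claim that, with $t=C\log^2n$, the following hold outside a set of mass $\negl$.
\begin{itemize}
\item[(a)] $g(u)\geq g*\varsigma_r(u)-t$ whenever $D(u,r)\subset D(0,R)$.
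\item[(b)] $f(u)\leq\phi(v)+t$ for $|u|\leq R$.
\item[(c)] $\int_{D(0,R)}g\leq nt$.
\item[(d)] Every unit disc in $D(0,R)$ contains at most $t$ particles.
\end{itemize}

For (a), let $\Lambda(s)=\int_0^{r^2}(\ell-s)_+\,d\ell/\ell^2$. A direct computation gives
$$\phi*\varsigma_r(u)-\phi(u)=b\Big(\sum_\mu\Lambda(|z_\mu-u|^2)-\frac{\nu r^2}2\Big).$$
The compression of $\prod_\mu e^{\Lambda(|z_\mu-u|^2)/2}$ to $\Lambda\mathcal F$ is diagonal in the Slater determinants of the $e^u_p$, as in \cite{Kostlan}. The orbital $p$ contributes the mean of $e^{\Lambda(s)/2}$ for a Gamma variable $s$ of shape $q=p+1$. The function $\Lambda(s)+\log s$ is concave, so
$$\Lambda(s)\leq\Lambda(q)-\log(s/q)+\theta\,(s/q-1),\qquad\theta=\min(q/r^2,1).$$
This mean is therefore at most
$$e^{\Lambda(q)/2}\,\frac{\sqrt q\,\Gamma(q-\frac12)}{\Gamma(q)}\Big(1-\frac\theta{2q}\Big)^{\frac12-q}e^{-\theta/2}\leq e^{\Lambda(q)/2+C/q}.$$
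The $p_\mu$ are distinct, so $\sum1/(p_\mu+1)\leq1+\log n$. Lemma \ref{lem:incomp} gives $\sum\Lambda(p_\mu+1)\leq\nu r^2/2+C\log n$. Hence $\mathbb E\,e^{(\phi*\varsigma_r-\phi)(u)/2b}\leq n^C$, and by Jensen's inequality the same holds with $f$ in place of $\phi$. Markov's inequality on a net of mesh $n^{-2}$ in $(u,r)$ proves (a).

For (b), we have $\mathbb E\big[e^{\phi(u)-\phi(v)}\big]|W(u)|^2=|W(v)|^2\|a_u\Psi\|^2\leq n^C$. Since $(\log|W|^2)*\varsigma_1\geq-m$, Jensen's inequality gives $\mathbb E\,e^{f(u)-\phi(v)}\leq n^C$. We conclude as before.

For (c), integrating the Green function of the disc and using $(R^2-|z|^2)_+\geq R^2-|z|^2$ gives
$$\int_{D(0,R)}g\leq\pi b\Big(\sum_\mu|z_\mu|^2-\frac{n^2}{2\nu}\Big)+Cn .$$
The law of $\sum|z_\mu|^2$ is a mixture of Gamma laws, one for each homogeneous component of $a_v\Psi$. Their shapes are at most $n^2/2\nu+Cn$, and (c) follows. Finally (d) follows from \eqref{eq:pauli}.

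\emph{Step 2.} The rest of the proof is deterministic. The function $g$ is H\"older continuous with constant $n^C$ and vanishes on the boundary. Choose $\varepsilon=n^{-C}$ so small that $g$ varies by at most one over distances $\varepsilon$.

Let $d(u)=R-|u|$ and $\Theta=\log(R^2-|u|^2)$. Then $-\nabla^2\Theta\geq d^{-2}$, so $\Theta(u)-\Theta*\varsigma_{d(u)/2}(u)\geq1/72$. By (a), the function $g+100\,t\,\Theta$ cannot attain its minimum over $\{d\geq\varepsilon/2\}$ at a point with $d\geq\varepsilon$. Where $d\leq\varepsilon$ we have $g\geq-1$. Hence
\begin{equation}\label{eq:glower}
g\geq-C\log^3n\quad\text{on }D(0,R).
\end{equation}

Next we bound $g(v)$ from above, assuming that it is positive. We now take
$$d(u)=\min(R-|u|,|u-v|),\qquad\Theta=\log(R^2-|u|^2)-\log^2|u-v|,$$
so that again $-\nabla^2\Theta\geq d^{-2}$. Let $G\geq0$ be the Green function of the disc with pole $v$. Let $\alpha$ be $g(v)$ divided by the maximum of $G$ on $\{d\geq\varepsilon/2\}$, which is $O(\log n)$. For $\varepsilon$ a small enough power of $n$, we have $g-\alpha G\geq-2$ where $\varepsilon/2\leq d\leq\varepsilon$. The same argument gives $g\geq\alpha G-C\log^4n$ on $\{d\geq\varepsilon/2\}$. The integral of $G$ over this set is at least $n/C$. So (c) and \eqref{eq:glower} give $\alpha\leq C\log^4n$, and $g(v)\leq C\log^5n$.

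By (b), $\phi(v)+t-h$ is a non-negative harmonic function. Since $\log|Q|$ is subharmonic, $\phi(v)\leq f(v)+k$, so its value at $v$ is at most $C\log^5n$. By Harnack's inequality it is $O(\log^5n)$ in the bulk. With \eqref{eq:glower} we get $f\geq\phi(v)-C\log^5n$ there. Finally (d) gives $\phi(u)\geq f(u)-Ct\log n$ at distance $1/n$ or more from the particles.
\end{proof}

\section{Translation invariance away from the quasiholes}\label{sec:translation}

From now on we assume $(\mathrm G_k)$.

\subsection{Local operators preserving the zero modes}

The next lemma is the usual spectral filter \cite{HK}, combined with a Lieb--Robinson bound for continuum fermions of the kind proved in \cite{GNRS,BD}.

\begin{lemma}\label{lem:filter}
Let $B$ be a local observable with support $S$. There is a number preserving operator $\tilde B$ of norm at most $n^C$ such that $\tilde BP=\hat B$ and $P\tilde B=PB$ on $\Lambda^n\mathcal F$, and, for bounded $p$,
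\begin{equation}\label{eq:quasi}
\|[\tilde B,c_p^{y\#}]\|\leq n^Ce^{-\sqrt{\dist(y,S)}/C}.
\end{equation}
\end{lemma}

\begin{proof}
Let $B_t=e^{itH}Be^{-itH}$. For $c=c_p^{y\#}$ we have $\frac d{dt}[B_t,c]=i[H,[B_t,c]]-i[B_t,[H,c]]$, and the first term preserves the norm. Fix $p_0\geq k$ and let $f_t(y)$ be the largest of the norms $\|[B_t,c_p^{y\#}]\|$ with $p\leq p_0$. The overlaps $\langle e_p^y,e_{p'}^{y'}\rangle$ have Gaussian decay. Expanding $[H,c]$ by \eqref{eq:second} and using the Leibniz rule gives, for $t\geq0$,
$$f_t(y)\leq Ce^{-\dist(y,S)}+C\int_0^t\!\!\int e^{-2|y-y'|}f_s(y')\,d^2y'\,ds .$$
Iterating, and treating $t<0$ likewise, we get $f_t(y)\leq Ce^{C|t|-\dist(y,S)}$.

On $\Lambda^n\mathcal F$ we have $\|H\|\leq n^{k+1}$. Choose a function $\chi(E)=\int\check\chi(t)e^{itE}dt$ equal to $1$ on $[-n^{k+1},0]$ and to $0$ outside $(-n^{k+1}-\kappa,\kappa)$. Taking both transitions in a suitable Gevrey class, we can ensure $|\check\chi(t)|\leq n^Ce^{-\sqrt{|t|}}$. Set $\tilde B=\int\check\chi(t)B_t\,dt$. Then $\tilde BP=\chi(H)BP=PBP$ by the gap, and $P\tilde B=PB\chi(-H)=PB$. Splitting the integral at $|t|=\dist(y,S)/2C$ gives \eqref{eq:quasi}.
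\end{proof}

If the supports of $B_1$ and $B_2$ are at distance $d$, we can commute $\tilde B_1$ through $B_2$ in $PB_1B_2P=P\tilde B_1B_2P$. Exchanging their roles as well, we obtain on $Z_n$
\begin{equation}\label{eq:clustering}
\widehat{B_1B_2},\quad\hat B_1\hat B_2\quad\text{and}\quad\hat B_2\hat B_1\qquad\text{differ by at most }n^Ce^{-\sqrt d/C}.
\end{equation}

We also need to localize $\tilde B$ strictly in position space. Fix $x$ and put $T=n^{1/10}$. Call a particle \emph{inner} if it lies in $D(x,T)$. We regard $\Lambda\mathcal F$ as a subspace of the Fock space over the full Gaussian $L^2$ space.

\begin{lemma}\label{lem:strict}
Let $O$ be $\tilde B$ or $\tilde B_1\tilde B_2$, for local observables at $x$. There is an operator $O'$ on the larger Fock space, of norm at most $n^C$, with the following properties. It acts only on the coordinates of the inner particles and preserves their number. It vanishes when this number exceeds $T^3$. For $\xi\in\Lambda\mathcal F$,
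$$\|(O-O')\xi\|\leq e^{-n^{1/20}/C}\|\xi\| .$$
\end{lemma}

\begin{proof}
We have $c_p^x=\frac1\pi\int\langle e_p^x,e_0^y\rangle c_0^y\,d^2y$, and the overlap is at most $(e/4)^{p/2}$ for $|y-x|\leq\sqrt p/2$. So \eqref{eq:quasi} gives $\|[O,c_p^{x\#}]\|\leq n^Ce^{-p^{1/4}/C}$ for $p\geq T^2/4$.

Average $O$ successively over conjugation by the unitaries $c_p^x+c_p^{x*}$ and $i(c_p^x-c_p^{x*})$, $p\geq T^2/4$. Then average over the group generated by the particle number. These operations change $O$ by at most a constant times the sum of the above commutator norms. The result is a number preserving polynomial in the $c_p^{x\#}$ with $p<T^2/4$.

The restrictions of these orbitals to $D(x,T)$ remain orthogonal, and differ from the orbitals by $e^{-T^2/C}$. Replace each orbital by its normalized restriction, and multiply by the indicator function of $\mathcal N_{D(x,T)}\leq T^3$. By \eqref{eq:pauli}, the last step costs at most $e^{-T^3/C}$ on $\Lambda\mathcal F$.
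\end{proof}

\subsection{A Liouville argument}

\begin{proposition}\label{prop:translation}
Let $B$ be a local observable at a point $x$ of the bulk, macroscopically far from the quasiholes. Then
$$[J,\hat B]\Psi\approx0,\qquad[J^*,\hat B]\Psi\approx0 .$$
Consequently $\hat B\Psi$ and $\hat B\partial_\gamma\Psi$ change by $\negl$ when $B$ is translated along a path of such points of length $O(R)$.
\end{proposition}

\begin{proof}
Let $O$ and $O'$ be as in Lemma \ref{lem:strict}. We first show that $[J,O]\Psi\approx0$. Choose a macroscopic $r$ such that $D(x,3r)$ lies in the bulk and contains no quasihole.

\emph{Step 1.} Fix the positions of $n-k$ particles, and consider the functions of $u$
$$h_1(u)=\frac{A(u)O\Psi}{Q(u)^bW(u)},\qquad h_2(u)=\frac{O'A(u)\Psi}{Q(u)^bW(u)} .$$
The vector $O\Psi$ is a zero mode. By Lemma \ref{lem:entire}, $h_1$ is holomorphic in $D(x,3r)$. On the other hand, let $Q_\inn$ be the factor of $Q$ due to the inner particles. The other factor commutes with $O'$, so $h_2=Q_\inn^{-b}\,O'(Q_\inn^b\Phi)$. Thus $h_2$ is rational, has all its poles in $D(x,T)$, and is bounded at infinity.

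Let $v$ be in the bulk, outside $D(x,3r)$. For every $s\in[r,2r]$, Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
h_2'(v)=\frac1{2\pi i}\oint_{|u-x|=s}\frac{h_1(u)-h_2(u)}{(u-v)^2}\,du .
\end{equation}
Put $\mathcal E(v)=\sum_{\mu\text{ inner}}(v-z_\mu)^{-1}$ and $\zeta_u=a_uO\Psi-O'a_u\Psi$. Pointwise in the particle positions,
$$e^{\phi(v)/2}|W(v)h_2'(v)|=b\,\big|[O',\mathcal E(v)]a_v\Psi\big|,\qquad e^{\phi(u)/2}|W(u)|\,|h_1(u)-h_2(u)|=|\zeta_u| .$$
By \eqref{eq:quasi} and Lemma \ref{lem:strict}, $\|\zeta_u\|\leq e^{-n^{1/20}/C}$ on the annulus $r\leq|u-x|\leq2r$.

It remains to compare the weights. Let $\phi_0$ be $\phi$ with all inner particles moved to $x$. When there are at most $T^3$ of them, $\phi_0-\phi=O(T^4/R)=o(1)$ outside $D(x,r)$. Let $\mathcal G$ be the set of configurations with at most $T^3$ inner particles for which
$$\phi_0(u)\geq\phi_0(v)-\log^6n$$
at all points of the annulus at distance $1/n$ or more from the particles. Its indicator function commutes with $O'$. By Proposition \ref{prop:potential} and \eqref{eq:pauli}, the part of $[O',\mathcal E(v)]a_v\Psi$ outside $\mathcal G$ has norm $\negl$.

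On $\mathcal G$, average \eqref{eq:cauchy} over the circles which stay $1/n$ away from the particles. The excluded radii have total length at most $2$. We get
$$\big|[O',\mathcal E(v)]a_v\Psi\big|^2\leq n^Ce^{\log^6n}\int_{r\leq|u-x|\leq2r}|\zeta_u|^2\,d^2u .$$
Integrating over the particle positions gives $[O',\mathcal E(v)]a_v\Psi\approx0$. The orbitals in $a_v$ are exponentially small on $D(x,T)$, so also
\begin{equation}\label{eq:field}
a_v[O',\mathcal E(v)]\Psi\approx0 .
\end{equation}

\emph{Step 2.} Let $\xi_j=R^{-j}\big[O',\sum_{\mu\text{ inner}}(z_\mu-x)^j\big]\Psi$. Then $\xi_0=0$ and $\|\xi_j\|\leq n^C(T/R)^j$. Fix $p$ and expand \eqref{eq:field} in multipoles:
$$a_v\sum_{j=1}^p\Big(\frac R{v-x}\Big)^j\xi_j=O(n^{C-2p/5}),$$
where the exponent $C$ does not depend on $p$. Let $v_1,\dots,v_p$ range over macroscopically separated discs of admissible points $v$. Apply the other $p-1$ operators $a_{v_i}$ to each of these $p$ relations, and invert the Vandermonde matrix. This gives $a_{v_1}\cdots a_{v_p}\xi_1=O(n^{C-2p/5})$.

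Now $R\,\xi_1=[O',J]\Psi\approx[O,J]\Psi$. Indeed $(O-O')J\Psi\approx0$ by Lemma \ref{lem:strict}. For $\zeta=(O-O')\Psi$ we have $\|J\zeta\|^2\leq\|\zeta\|\,\||J|^2\zeta\|$. The last factor is at most $n^C$, because $\Psi$ and $O\Psi$ are low-lying and $O'$ changes the value of $J$ by at most $2T^4$.

The vector $[O,J]\Psi$ is a low-lying zero mode, so Lemma \ref{lem:cluster} shows that it is $O(n^{C-2p/5})$. Since $p$ is arbitrary, $[J,O]\Psi\approx0$. Taking $O=\tilde B$ proves the first claim.

\emph{Step 3.} The operator $B_1=[J^*,B]$ is a combination of local observables at $x$ with coefficients $O(R)$. Since $\hat B_1=[J^*,\hat B]$ and $\hat B_1^*=[\hat B^*,J]$,
$$\|\hat B_1\Psi\|^2=\langle\Psi,[\hat B^*\hat B_1,J]\Psi\rangle-\langle\Psi,\hat B^*[\hat B_1,J]\Psi\rangle .$$
Both terms are $\negl$ by Step 2. This proves the second claim.

The derivative of a translate of $B$ is a combination of its commutators with $J$ and $J^*$, which gives the statement on $\hat B\Psi$. The statement on $\hat B\partial_\gamma\Psi$ follows from Cauchy's estimate in $w_\gamma$ on a disc of radius $n^{-C}$, using Lemma \ref{lem:deriv}.
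\end{proof}

\section{Computation of the Berry connection}\label{sec:berry}

\subsection{Applying the Ward identities}

Ward identities are a standard tool for Laughlin states, see e.g.\ \cite{CLW}. Here Proposition \ref{prop:translation} allows us to remove their unknown local terms by contour integration. We single out the quasihole $w_1$, put $r=\delta R/5$, and define its dipole moment
$$\Pi=P\sum_\mu(z_\mu-w_1)1_{|z_\mu-w_1|<r}\,P .$$

\begin{proposition}\label{prop:dipole}
We have
$$\Pi\Psi\approx0,\qquad\Big(\partial_1-\frac{\bar w_1}b\Big)\Psi\approx-\Pi^*\Psi .$$
\end{proposition}

\begin{proof}
Let $N_u=a_u^*a_u$ and $B_{u,z}=a_u^*\rho_za_u$. Pair \eqref{eq:wardJ} and \eqref{eq:wardT} with $a_u\xi$ for polynomial $\xi\in Z_n$. In the scalar product, $\partial_{z_\mu}$ acts as multiplication by $\bar z_\mu$. Using \eqref{eq:second} we obtain
\begin{align}
e^{-k|u|^2/2}Pa_u^*\,\partial_uA(u)\Psi&=\frac b\pi\int\frac{\hat B_{u,z}\Psi}{u-z}\,d^2z+\sum_\gamma\frac{\hat N_u\Psi}{u-w_\gamma},\label{eq:first}\\
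e^{-k|u|^2/2}Pa_u^*\Big(L(u)-\frac{\bar w_1}b\partial_uA(u)\Big)\Psi&=\frac1\pi\int\Big(\frac{\bar z-\bar w_1}{u-z}+\frac b{(u-z)^2}\Big)\hat B_{u,z}\Psi\,d^2z\nonumber\\
&\quad+\sum_\gamma\hat N_u\Big(\frac{(\partial_\gamma-\bar w_1/b)\Psi}{u-w_\gamma}+\frac{\Psi}{(u-w_\gamma)^2}\Big).\label{eq:secondward}
\end{align}
The singularity at $z=u$ is harmless, because $\|B_{u,z}\|\leq|u-z|^2$.

Let $\zeta=u-w_1$ satisfy $2r\leq|\zeta|\leq3r$. We describe how each term depends on $u$, up to $\negl$. By Proposition \ref{prop:translation}, the vectors $\hat N_u\Psi$ and $\hat N_u\partial_\gamma\Psi$ are constant.

\begin{itemize}
\item \emph{The left hand sides.} By \eqref{eq:cov} and Proposition \ref{prop:translation}, these are polynomials in $\bar\zeta$ with constant vector coefficients. The degree is at most one in \eqref{eq:first} and at most two in \eqref{eq:secondward}.

\item \emph{The region $|z-u|\leq n^{1/20}$.} Here $B_{u,z}$ is a local observable at $u$, so $\hat B_{u,z}\Psi$ depends only on $z-u$. The contribution is constant in \eqref{eq:first} and affine in $\bar\zeta$ in \eqref{eq:secondward}.

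\item \emph{The rest of the annulus $r\leq|z-w_1|\leq4r$.} By \eqref{eq:clustering}, $\hat B_{u,z}\Psi\approx\hat\rho_z\hat N_u\Psi\approx\hat N_u\hat\rho_z\Psi$. By Proposition \ref{prop:translation} this vector depends on neither $u$ nor $z$. Rotating the remaining scalar integral around $w_1$, the contribution is a function of $|\zeta|$ times $\zeta^{-1}$ in \eqref{eq:first}, and times $\zeta^{-2}$ in \eqref{eq:secondward}.

\item \emph{The regions $|z-w_1|<r$ and $|z-w_1|>4r$.} Here $\hat B_{u,z}\Psi$ can be replaced by $\hat\rho_z$ applied to the constant vector $\hat N_u\Psi$. The error in \eqref{eq:clustering} is integrable in $z$. The outer region, like the terms with $\gamma\neq1$, then gives a function holomorphic in $|\zeta|<4r$.
\end{itemize}

Integrate \eqref{eq:first} against $\zeta\,d\zeta/2\pi i$ over a circle centered at $w_1$. Only the inner disc contributes, and we find $\Pi\hat N_u\Psi\approx0$. By \eqref{eq:clustering}, $\hat N_u\Pi\Psi\approx0$.

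Next integrate \eqref{eq:secondward} against $d\zeta/2\pi i$. The surviving terms are the inner disc, the simple pole at $w_1$, and the terms linear in $\bar\zeta$. Thus, for some constant vector $Y$,
$$|\zeta|^2\,Y\approx\Pi^*\hat N_u\Psi+\hat N_u\Big(\partial_1-\frac{\bar w_1}b\Big)\Psi .$$
The right hand side is constant. Comparing $|\zeta|=2r$ with $|\zeta|=3r$ gives $Y\approx0$.

We have shown that $\hat N_u\xi\approx0$ for all $u$ in the annulus, where $\xi$ is either $\Pi\Psi$ or $(\partial_1-\bar w_1/b+\Pi^*)\Psi$. Both are low-lying zero modes of norm at most $n^C$. Hence $\|a_u\xi\|^2=\langle\xi,\hat N_u\xi\rangle=\negl$, and Lemma \ref{lem:cluster} gives $\xi\approx0$.
\end{proof}

\subsection{Holonomy and the Gram matrix}

\mainhol*

\begin{proof}
Normalize $\Psi_F$ and $\Psi_{F'}$ at the point $w$. Applying Proposition \ref{prop:dipole} to both,
$$\Big\langle\Psi_{F'},\Big(\partial_1-\frac{\bar w_1}b\Big)\Psi_F\Big\rangle\approx-\langle\Pi\Psi_{F'},\Psi_F\rangle\approx0 .$$
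The same holds for every quasihole, which is the first claim.

Along a braid, consider the section $s=\exp\big(-\frac1b\sum_\gamma\int\bar w_\gamma dw_\gamma\big)\Psi_F$. Since $\Psi_F$ is holomorphic in $w$, its Berry covariant derivative with respect to arc length has norm $\negl\|s\|$. Parallel transport is unitary. By Gronwall's inequality, $s$ therefore differs from the parallel transport of its initial value by $\negl$ in relative norm. Its final value is $e^{-2i\mathcal A(\beta)/b}\Mon(\beta)\Psi_F$.
\end{proof}

\maingram*

\begin{proof}
Let $B$ be the identity or a local observable at $x$. Define a sesquilinear form on $\mathcal B$ by
$$M_B(F',F)=e^{-\frac1b\sum_\gamma|w_\gamma|^2}\langle\Psi_{F'},B\Psi_F\rangle .$$
By Theorem \ref{thm:hol}, $M_1$ changes by $\negl\|M_1\|$ along any path of length $O(R)$ in the bulk which keeps the quasiholes macroscopically separated.

Suppose that $w_1$ is macroscopically far from $x$, and decrease $\delta$ so that the disc defining $\Pi$ is far from $x$ too. By \eqref{eq:clustering} and Proposition \ref{prop:dipole}, for normalized states,
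$$\Big\langle\Psi_{F'},B\Big(\partial_1-\frac{\bar w_1}b\Big)\Psi_F\Big\rangle\approx-\langle\Pi\Psi_{F'},\hat B\Psi_F\rangle\approx0 .$$
The same holds for $B^*$. So $M_B$ also changes by $\negl\|M_1\|$ along such paths, provided the moving quasiholes stay macroscopically far from $x$.

At most one quasihole lies in $D(x,\delta R/3)$. We can therefore hold one quasihole fixed and braid the other $m-1$ along paths avoiding $x$. After rescaling by $R$, compactness allows us to choose generators of this braid group with uniform lengths and separations. Thus $M_B$ is invariant under these generators up to $\negl\|M_1\|$. By (C3) and Schur's lemma, it is within $\negl\|M_1\|$ of a multiple of $(\cdot,\cdot)$. The estimate is uniform in $n$, since at most two projective representations occur.

For $B=1$, the multiple can be taken independent of $w$, since any two points of $\mathcal M_\delta$ are joined by a path as above. This is the first claim. Comparing $M_B$ with $M_1$ gives the second.
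\end{proof}

\end{document}
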